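# Dynamical percolation driven by an arbitrary measure, and the exact mixing exponent of Liouville dynamical percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that dynamical percolation on the triangular lattice, with update rates given by any finite measure, has a scaling limit in the Skorokhod topology. The limit is constant in time if and only if the $5/4$-Riesz potential of the measure is infinite almost everywhere with respect to the measure. It follows that Liouville dynamical percolation converges in the Skorokhod topology for every $\gamma\in[0,2)$, and is frozen at the critical value $\gamma=\sqrt{3/2}$. For every $\gamma<\sqrt{3/2}$ we also determine the exact decorrelation exponent of crossing events.

## 1. Introduction

Let $D\subset\mathbb C$ be a bounded simply connected domain with smooth boundary. Let $\mathscr H$ be its Schramm–Smirnov space [SS], in which a configuration is identified with the set of quads that it crosses.

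Write $\mathbb P_\eta$ for critical site percolation on the triangular lattice of mesh $\eta$. Let $H_x$ be the hexagon of the site $x$, with boundaries assigned so that the hexagons partition the plane. Let $\alpha=\alpha_\eta$ be the probability of four alternating arms from a site to distance $1$.

Given a finite Borel measure $\sigma$ on $D$, the process $\omega^\sigma_\eta(\cdot)$ starts from $\mathbb P_\eta$ and resamples each site $x$ independently at rate
$$\sigma[x]:=\sigma(H_x)/\alpha .$$

*Liouville dynamical percolation* (LDP) is the case $\sigma=\mu_\gamma$. Here $\mu_\gamma$ is the Gaussian multiplicative chaos of an independent centred Gaussian field $h$ with covariance
$$\mathsf K(z,w)=-\log|z-w|+g_0(z,w),\qquad g_0\in C(\overline D\times\overline D).$$

### Previous results

Garban, Pete and Schramm [GPS18] proved Skorokhod convergence when $\sigma$ is Lebesgue measure, together with an $O(t^{-2/3})$ bound on the covariance of crossing events. Garban, Holden, Sepúlveda and Sun [GHSS, Theorems 1.3 and 1.4] proved the following for LDP.

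- Skorokhod convergence holds for $\gamma<2-\sqrt{5/2}\approx0.42$.
- For the remaining $\gamma<2$, except $\gamma=\sqrt{3/2}$, convergence holds for finite-dimensional laws and in $L^1$ in time. The limit is constant for $\gamma>\sqrt{3/2}$.
- The limit is mixing for $\gamma<\sqrt{3/2}$.
- For $\gamma<\sqrt{3/4}$, the covariance of a rectangle crossing is $o(t^{-\xi})$ for every $\xi<\frac25\cdot\frac{3/4-\gamma^2}{3/4+\gamma^2}$.

They leave open whether Skorokhod convergence holds beyond $2-\sqrt{5/2}$ [GHSS, Remark 1.10], and they do not treat $\gamma=\sqrt{3/2}$. I know of no later improvement of these results.

### New results

Define
$$U^\sigma(z)=\int|z-w|^{-5/4}\sigma(dw),\qquad \sigma_{\rm reg}=\sigma|_{\{U^\sigma<\infty\}},\qquad \sigma_{\rm sing}=\sigma|_{\{U^\sigma=\infty\}}.$$

**Theorem A.** *Let $\sigma$ be any finite Borel measure on $D$.*

1. *As $\eta\to0$, $\omega_\eta^\sigma$ converges in law, in the Skorokhod topology and for finite-dimensional laws, to a stationary reversible càdlàg Markov process $\omega^\sigma$ on $\mathscr H$.*
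2. *The processes $\omega^\sigma$ and $\omega^{\sigma_{\rm reg}}$ have the same law.*
3. *The process $\omega^\sigma$ is a.s. constant in time if and only if $\sigma_{\rm reg}=0$.*

**Theorem B.** *For every $\gamma\in[0,2)$, LDP converges in law in the Skorokhod topology, both for almost every $h$ and after averaging over $h$. The limit is constant in time if and only if $\gamma\ge\sqrt{3/2}$.*

**Theorem C.** *Let $0\le\gamma<\sqrt{3/2}$, and let $q$ be the positive solution of*
$$\gamma^2q^2+(\gamma^2+\tfrac32)\,q=1 .$$
*Let $f$ be the crossing indicator of a rectangular quad, let $\omega$ be the limiting LDP, and put $\Phi(t)=\operatorname{Cov}\big(f(\omega(0)),f(\omega(t))\mid h\big)$. Then, as $t\to\infty$,*
$$\mathbb E\,\Phi(t)=t^{-q+o(1)},\qquad\text{and almost surely}\qquad \Phi(t)=t^{-q+o(1)} .$$

For $\gamma=1/\sqrt6$, the value associated with uniform triangulations, $q=\sqrt{31}-5\approx0.568$. The previous bound was $14/55\approx0.255$. We do not treat the near-critical and spanning tree models of [GHSS].

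The splitting $\sigma=\sigma_{\rm reg}+\sigma_{\rm sing}$ follows Kahane's theory of multiplicative chaos, and the capacity criterion is modelled on Lyons's criterion for percolation on trees [Ly]. The idea of truncating the measure, and the use of Fourier analysis, come from [GHSS]. The main new step is Section 4. It shows that, with high probability, the clocks of $\sigma_{\rm sing}$ never ring at a pivotal site, although the expected number of such rings need not tend to zero.

## 2. Notation and quoted results

Open is $1$ and closed is $0$. The configuration $\omega^x$ is $\omega$ flipped at $x$, and $\omega^{X\to a}$ is $\omega$ with all sites of $X$ set to $a$. Put $\nabla_xg(\omega)=g(\omega^{x\to1})-g(\omega^{x\to0})$. Norms and inner products are those of $L^2(\mathbb P_\eta)$. Constants never depend on $\eta$.

The semigroup of $\omega_\eta^\sigma$ is $P^\sigma_t=e^{-t\mathcal L^\sigma}$, where $\mathcal L^\sigma=\sum_x\sigma[x](I-\mathbb E_x)$ and $\mathbb E_x$ averages over $\omega_x$. Its Dirichlet form is
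$$\mathcal E^\sigma(g)=\tfrac14\sum_x\sigma[x]\,\mathbb E(\nabla_xg)^2 .$$
The Walsh function of a set $S$ of sites is an eigenfunction of every $\mathcal L^\sigma$, with eigenvalue $\sigma[S]=\sum_{x\in S}\sigma[x]$. Hence
$$\langle g,P_t^\sigma g\rangle=\sum_S\hat g(S)^2e^{-t\sigma[S]},\tag{1}$$
$$\|P_t^{\sigma+\tau}g-P_t^\sigma g\|^2\le\|P_t^\tau g-g\|^2\le t\,\mathcal E^\tau(g),\qquad \|P_t^\sigma g-P_t^\tau g\|\le t\,\|(\mathcal L^\sigma-\mathcal L^\tau)g\|.\tag{2}$$

We use the following known results.

**(F1) Arm estimates.** Four alternating arms cross an annulus of radii $\eta\le r\le R$ with probability $\asymp(r/R)^{5/4}$, by [DGLZ] and quasi-multiplicativity [N]. In particular $\alpha\asymp\eta^{5/4}$. Six alternating arms have probability at most $C(r/R)^2$ [N]. In a half-plane, the alternating two- and three-arm exponents are $1$ and $2$ [SW]. We only use the resulting upper bounds $C(r/R)^{0.9}$ and $C(r/R)^{1.9}$.

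**(F2) Arm separation** (Kesten; see [N, Section 4], including the definitions). Let $\Lambda(y,r)$ be the lattice rhombus centred at $y$ and inscribed in the disc $B(y,r)$.

- (i) Requiring four alternating arms to be well separated and to land in prescribed areas costs a constant factor.
- (ii) For each $\epsilon>0$ there is $\delta>0$ with the following property. Outside an event of probability at most $\epsilon$, determined by the sites of $\Lambda(y,R)$, any disjoint arms across $\Lambda(y,R)\setminus\Lambda(y,R/2)$ can be made $\delta$-separated on the inner boundary, keeping their colours and outer endpoints.
- (iii) By RSW and the generalised FKG inequality, separated arms can be joined along corridors of bounded shape at constant cost, provided that corridors of opposite colours are disjoint.

In particular, a site of a quad at distance at least $\rho$ from its boundary is pivotal with probability $\asymp\alpha$.

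**(F3) The quad space** [SS, Theorems 1.13 and 1.19, Lemma 5.1 and its proof]. The space $\mathscr H$ is compact and metrizable. The crossing events of any dense family of quads generate its Borel $\sigma$-field. Let $\mathbb P_0$ be the limit of $\mathbb P_\eta$ (see [GPS13, Section 2.3]). Crossing events are $\mathbb P_0$-continuity sets. If $Q_\eta\to Q$, then the $\mathbb P_\eta$-probability that exactly one of $Q_\eta$ and $Q$ is crossed tends to $0$. Finally, *factorization* holds: the quads avoiding a given circle, or a given finite union of segments, generate the whole $\sigma$-field up to $\mathbb P_0$-null sets.

**(F4) The homogeneous case.** Theorem A(1) holds for Lebesgue measure [GPS18].

**(F5) A maximal inequality** (Kipnis–Varadhan; see [KL, Appendix 1, Theorem 11.1]). For a stationary reversible chain,
$$\mathbb P\Big(\sup_{t\le T}|g(\omega(t))|\ge1\Big)\le C\big(\|g\|^2+T\mathcal E(g)\big)^{1/2}.$$

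**(F6) Potential theory for the kernel $|z|^{-5/4}$** [La, Chapter II]. A compact set $K$ has an equilibrium measure $\nu$, supported on $K$ and of mass $\operatorname{Cap}K$. It satisfies $U^\nu\le1$ everywhere, and $U^\nu=1$ on $K$ outside a set of zero capacity. Capacity is continuous along decreasing sequences of compact sets.

Call a Borel set *polar* if all its compact subsets have zero capacity. The set $\{U^\sigma=\infty\}$ is polar, since $\int U^\sigma d\nu=\int U^\nu d\sigma<\infty$ for every equilibrium measure $\nu$.

## 3. Percolation estimates

Fix finitely many polygonal quads and a number $\rho>0$. Constants may depend on both. Let $\Gamma$ be the union of the boundaries of the quads, and let $f$ be a $\{0,1\}$-valued function of their crossing events. Unless a function is specified, "pivotal" means pivotal for at least one of the quads, and $\chi_x$ is the indicator that $x$ is pivotal. Put
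$$\kappa(z)=1+\sum_v|z-v|^{-5/4},\qquad k(x,y)=(|x-y|\vee\eta)^{-5/4},$$
where $v$ runs over the vertices and marked points of the quads. For $z\in H_x$ and $w\in H_y$ we have $k(x,y)\le C|z-w|^{-5/4}$. Thus, for any measure $\nu$,
$$\sum_x\nu(H_x)k(x,y)\le C\,U^\nu(w)\qquad(w\in H_y).\tag{3}$$

For a list $X$ of sites, let $J(X)$ be the event that each site of $X$ is pivotal in some configuration that agrees with $\omega$ off $X$. The configuration may depend on the site.

**Lemma 1.** (a) *Let $z\in H_y$. The probability that $y$ is pivotal in some configuration agreeing with $\omega$ on $B(y,\rho)$ is at most $C\alpha\kappa(z)$.*

(b) *For sites at distance at least $\rho$ from $\Gamma$, not necessarily distinct,*
$$\mathbb P(J(x,y))\le C\alpha^2k(x,y),\qquad \mathbb P(J(x,x',y))\le C\alpha^3k(x',y)\,[k(x,y)+k(x,x')].$$

*Proof.* (a) It suffices to treat one quad. Let $d\le d'$ be the distances from $y$ to its boundary and to its set of vertices and marked points, both truncated below at $\eta$. The event forces four arms from $y$ to distance $cd$, and three half-plane arms from distance $Cd$ to $cd'$. Its probability is therefore at most
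$$C(\eta/d)^{5/4}(d/d')^{1.9}\le C(\eta/d')^{5/4}\le C\alpha\kappa(z).$$

(b) Four arms cross every annulus that surrounds one of the sites, lies within distance $\rho/2$ of it, and contains none of the sites. For three sites, let $m\le M$ be the smallest and largest mutual distances, truncated below at $\eta$. There are disjoint such annuli with radii of the following orders:

- $(\eta,m)$ around each of the two closest sites;
- $(m,M)$ around this pair;
- $(\eta,M)$ around the third site;
- $(M,1)$ around all three.

Annuli of bounded aspect ratio are omitted. Independence gives the bound $C\alpha^3(mM)^{-5/4}$, which implies the claim. The case of two sites is the same. ∎

**Lemma 2.** *Suppose that $R\ge2r$ and that $B(z,2R)$ avoids $\Gamma$. Fix a configuration on $B(z,R)\setminus B(z,r)$ without six alternating arms. At most two of its open clusters cross the annulus. Let $u=1$ if there are two and they are joined by an open path in $B(z,R)$, and let $u=0$ otherwise. Then $f$ is a function of $u$ and of the sites outside $B(z,R)$.*

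*Proof.* By duality, three open crossing clusters would give six alternating arms. Two open sites on the outer boundary are connected in $B(z,R)$ exactly when they lie in the same cluster of the annulus, or lie in the two crossing clusters and $u=1$. These connections, together with the outside sites, determine all the crossings. ∎

**Lemma 3.** *Consider one quad $Q$ and a site $y\in Q$ at distance at least $\rho$ from $\partial Q$. Write $\mathbb P^y=\mathbb P(\,\cdot\mid\chi_y=1)$. For each $\epsilon>0$ there is $c_\epsilon>0$, depending only on $\epsilon,Q,\rho$, with the following property.*

*Let $0<r<R\le\rho/2$, let $a\in\{0,1\}$, and let $\eta$ be small in terms of $r$ and $\epsilon$. Let $E$ be an event determined by the sites outside $B(y,R)$, with $\mathbb P^y(E)\ge\epsilon$. If $100r\le|x-y|\le R/100$, then*
$$\mathbb P^y\big(E,\ x\text{ is pivotal in }\omega^{B(y,r)\to a}\big)\ge c_\epsilon\,\alpha\,|x-y|^{-5/4}.$$

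*Proof.* Let $O$ be the event that, outside $\Lambda(y,R/2)$, two open arms join this rhombus to the two sides of $Q$ to be crossed, and two closed arms join it to the other two sides. By independence,
$$\mathbb P(E,\chi_y=1)\le C(\eta/R)^{5/4}\,\mathbb P(E\cap O).$$
Hence $\mathbb P(E\cap O)\ge c\epsilon R^{5/4}$.

Apply (F2)(ii) with a parameter $\epsilon'$. The exceptional event is independent of the arms outside $\Lambda(y,R)$, so its intersection with $O$ has probability at most $C\epsilon'R^{5/4}$. Take $\epsilon'$ to be a small multiple of $\epsilon$, and apply the pigeonhole principle to the landing areas. With probability at least $c(\epsilon)R^{5/4}$, the event $E\cap O$ then occurs with separated arms landing in fixed areas.

Put $d=|x-y|$. Require also four separated arms from $x$ to $\partial\Lambda(x,d/4)$, from $y$ to $\partial\Lambda(y,d/4)$, and across $\Lambda(y,R/8)\setminus\Lambda(y,4d)$. By (F2)(i), all this has probability at least
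$$c(\epsilon)R^{5/4}(\eta/d)^{5/2}(d/R)^{5/4}\asymp c(\epsilon)\,\alpha^2d^{-5/4}.$$

Now join the arms of colour $a$ into one path between opposite sides of $Q$, passing through $x$ and then $y$. On each side of this path, join the arms of colour $1-a$ from $x$ and from $y$ to the outer arm of that colour. Use corridors outside the two small rhombi. We apply (F2)(iii) conditionally on the sites outside $B(y,R)$, so $E$ need not be monotone. The cost is a constant depending on $\epsilon$. Finally require $\omega_x=a$, which costs $1/2$.

The site $y$ is now pivotal. The two arms of colour $1-a$ from $x$ avoid $B(y,r)$, so $x$ is pivotal in $\omega^{B(y,r)\to a}$. Dividing by $\mathbb P(\chi_y=1)\le C\alpha$ gives the result. ∎

For $z\in H_x$ and $w\in H_y$, define
$$G_\eta(z,w)=\alpha^{-2}\,\mathbb P(x\text{ and }y\text{ are both pivotal for }f).$$

**Lemma 4.** *For distinct $z,w\in D\setminus\Gamma$,*
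$$\lim_{\delta\to0}\limsup_{\eta\to0}\ \operatorname{osc}_{B(z,\delta)\times B(w,\delta)}G_\eta=0 .$$

*Proof.* By symmetry, it suffices to show that $G_\eta(x,y)-G_\eta(x',y)\to0$ along any sequence with $\eta\to0$, sites $x,x'\to z$ and sites $y\to w$. Fix $R$ such that $B(z,4R)$ and $B(w,4R)$ are disjoint subsets of $D\setminus\Gamma$.

*Step 1: shifting a disc.* Let $v=x'-x$. Choose a permutation of the sites of $B(z,3R)$ that equals translation by $v$ on $B(z,3R-|v|)$. Let $\Theta$ move the colours according to this permutation. It preserves $\mathbb P_\eta$. Put $\tilde f=f\circ\Theta$ and $\mathcal N=\{f\ne\tilde f\}$.

We claim that $\mathbb P(\mathcal N)\to0$. Given $\epsilon>0$, factorization provides a function $f'$ of finitely many quads avoiding $\partial B(z,3R)$, such that $\mathbb P(f\ne f')\le\epsilon$ for small $\eta$. On each of these quads, $\Theta$ eventually acts as the identity or as translation by $v$. Since $v\to0$, (F3) gives $\mathbb P(f'\ne f'\circ\Theta)\to0$. Hence $\limsup\mathbb P(\mathcal N)\le2\epsilon$, which proves the claim.

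Let $\mathcal A$ be the event that both $x$ and $y$ have four arms to distance $R$. It does not depend on $\omega_x$ or $\omega_y$. The probability that $x$ and $y$ are both pivotal for $\tilde f$ is $\alpha^2G_\eta(x',y)$. If the statement "$x$ and $y$ are both pivotal" holds for exactly one of $f$ and $\tilde f$, then $\mathcal A$ occurs and one of $\omega,\omega^x,\omega^y$ lies in $\mathcal N$. Therefore
$$|G_\eta(x,y)-G_\eta(x',y)|\le3\alpha^{-2}\,\mathbb P(\mathcal A\cap\mathcal N).$$

*Step 2: removing the microscopic conditioning.* Fix $r<R/4$. For $a,b\in\{0,1\}$, build a configuration $\omega^{ab}$ from $\omega$ as follows.

- Resample $B(x,r)$ and $B(y,r)$ independently.
- Replace the configuration in $B(x,2r)\setminus B(x,r)$ by percolation conditioned on a surrounding circuit of colour $a$. By Harris's inequality, this can be coupled with the original configuration in that annulus so that sites of colour $a$ keep their colour.
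- Do the same around $y$ with colour $b$.

By RSW, the law of $\omega^{ab}$ has bounded density with respect to $\mathbb P_\eta$. Moreover $\omega^{ab}$ is independent of the restriction of $\omega$ to $B(x,r)\cup B(y,r)$.

Suppose that $\mathcal A$ holds and that neither annulus of radii $(2r,R)$, around $x$ or $y$, has six alternating arms. Consider the bit $u$ of Lemma 2 for the annulus around $x$. In $\omega$ it equals $\omega_x$. In $\omega^{ab}$ it equals $a$, because the two arms of colour $a$ survive outside $B(x,r)$ and are joined by the circuit. The same holds at $y$.

Lemma 2 also applies to $\tilde f$, since $\Theta$ is a translation on $B(x,2R)$ and the identity on $B(y,2R)$. So for $(a,b)=(\omega_x,\omega_y)$, we have $\omega\in\mathcal N$ if and only if $\omega^{ab}\in\mathcal N$. By (F1) and independence,
$$\mathbb P(\mathcal A\cap\mathcal N)\le C(\eta/R)^{5/2}(r/R)^{3/4}+C(\eta/r)^{5/2}\,\mathbb P(\mathcal N).$$
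Divide by $\alpha^2$, let $\eta\to0$, and then let $r\to0$. ∎

## 4. Polar sets cause no jumps

Call a polygonal quad $Q$ *admissible* for $\sigma$ if $\sigma(\partial Q)=0$ and $\int\kappa\,d\sigma<\infty$. Almost every small translate of a polygonal quad is admissible, by Fubini's theorem and the local integrability of $U^\sigma$. Hence there is a countable dense family $\mathcal Q_\sigma$ of admissible quads.

In this section $Q$ is one admissible quad and $f$ is its crossing indicator, so that $\chi_x=\nabla_xf$.

**Proposition 5.** *Let $K$ be a compact subset of the interior of $Q$ with zero capacity. For every $\epsilon>0$ and all small $\eta$, there is a function $g$ of the configuration, with values in $[0,1]$, such that*
$$\|g\|^2+\mathcal E^\sigma(g)+\alpha^{-1}\sum_y\sigma(H_y\cap K)\,\mathbb P(\chi_y=1,\ g<1)\le C\epsilon .$$
*The constant $C$ depends only on $Q$, $K$ and $\sigma$.*

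*Proof.* Fix $\rho$ with $\operatorname{dist}(K,\partial Q)\ge5\rho$.

*Step 1: construction.* Let $\nu^\delta$ be the equilibrium measure of the closed $3\delta$-neighbourhood of $K$, convolved with the uniform law on $B(0,\delta)$. It has a bounded density and is supported within distance $4\delta$ of $K$. By (F6), $U^{\nu^\delta}\le1$ everywhere, with equality on a neighbourhood of $K$. Its mass $|\nu^\delta|$ tends to $0$ with $\delta$. Hence $U^{\nu^\delta}\to0$ off $K$, and dominated convergence gives
$$\int_{K^c}\kappa\,U^{\nu^\delta}d\sigma\to0 .$$

Let $n$ be a large integer, to be chosen in terms of $\epsilon$. Put $R_1=\min(\rho/2,1/100)$. Given $R_j$, choose $\nu_j=\nu^\delta$ with $\delta<\rho/8$ so small that
$$|\nu_j|\le R_j^{5/2}/n,\qquad\int_{K^c}\kappa\,U^{\nu_j}d\sigma\le1/n.\tag{4}$$
Then choose $R_{j+1}<R_j^2/100$ so small that
$$\big(1+\max_{i\le j}\|\nu_i\|_\infty\big)R_{j+1}^{3/4}\le1/n,\tag{5}$$
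where $\|\nu_i\|_\infty$ is the supremum of the density. The mesh $\eta$ is taken small after all these choices. Define
$$W_j=\sum_x\nu_j[x]\,\chi_x,\qquad W=\frac1n\sum_{j=1}^nW_j .$$
By Lemma 1(b) and (3), for sites $x',y$ at distance at least $\rho$ from $\partial Q$,
$$\sum_x\nu_j(H_x)\,\mathbb P(J(x,x',y))\le C\alpha^3k(x',y).\tag{6}$$

*Step 2: a pivotal site on $K$ forces $W$ to be bounded below.* We show that there is $b=b(\epsilon)>0$, independent of $n$, such that for large $n$
$$\mathbb P^y(W<b)\le3\epsilon\qquad\text{whenever }H_y\cap K\ne\emptyset.\tag{7}$$

Fix $a\in\{0,1\}$. Let $X_j$ be the set of sites $x$ with $100R_{j+1}\le|x-y|\le R_j^2$, and put
$$Z_j=\sum_{x\in X_j}\nu_j[x]\,\chi_x\big(\omega^{B(y,R_{j+1})\to a}\big).$$

On the event $\{\chi_y=1,\ \omega_y=a\}$ we have $Z_j\le W_j$. To see this, take $a=1$, so that $f(\omega)=1$. If closing $x$ destroys the crossing in the larger configuration $\omega^{B(y,R_{j+1})\to1}$, then it also does so in $\omega$. The case $a=0$ is symmetric.

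Neither $Z_j$ nor $\chi_y$ depends on $\omega_y$. So (6) and (3) give
$$\mathbb E^yZ_j^2\le2\,\mathbb E^yW_j^2\le C .$$

Since $U^{\nu_j}(y)=1$, conditions (4) and (5) give
$$\sum_{x\in X_j}\nu_j(H_x)|x-y|^{-5/4}\ge1-C/n-o_\eta(1)\ge\tfrac12 .$$
Let $\mathcal F_j$ be generated by the sites outside $B(y,R_j)$, and put $b=c_\epsilon/8$. By Lemma 3, $\mathbb E^y[Z_j;E]\ge4b$ for every $E\in\mathcal F_j$ with $\mathbb P^y(E)\ge\epsilon$.

Put $m_j=\mathbb E^y[Z_j\mid\mathcal F_j]$. The event $E=\{m_j<4b\}$ has $\mathbb E^y[Z_j;E]<4b$, so $\mathbb P^y(m_j<4b)<\epsilon$. By Markov's inequality, with probability at least $1-2\epsilon$, at least half of the $m_j$ are at least $4b$. In that case $\frac1n\sum_jm_j\ge2b$.

The variable $Z_j$ is $\mathcal F_{j+1}$-measurable, so the $Z_j-m_j$ are martingale differences. Therefore
$$\mathbb P^y\Big(\Big|\frac1n\sum_j(Z_j-m_j)\Big|>b\Big)\le\frac{C}{nb^2}\le\epsilon$$
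for large $n$. Thus $\mathbb P^y(W<b\mid\omega_y=a)\le3\epsilon$ for each $a$, which proves (7).

*Step 3: gradients of $W$.* For every site $y$ and every $z\in H_y$, we claim that
$$\mathbb E(\nabla_yW_j)^2\le C\alpha\,\kappa(z)\,U^{\nu_j}(z).\tag{8}$$
We have $\nabla_y\chi_x=\nabla_x\chi_y\in\{-1,0,1\}$. It follows that
$$\{\nabla_y\chi_x\ne0,\ \nabla_y\chi_{x'}\ne0\}\subset J(x,x',y).$$
If $\operatorname{dist}(y,\partial Q)\ge\rho$, then (8) follows from (6) and (3).

Otherwise $B(y,\rho)$ is disjoint from $B(x,\rho)\cup B(x',\rho)$ for all relevant $x,x'$. Use Lemma 1(a) in the first region and the two-site annuli of Lemma 1(b) in the second. This gives $\mathbb P(J(x,x',y))\le C\alpha^3\kappa(z)k(x,x')$. Summing gives the bound $C\alpha\kappa(z)|\nu_j|$. Since $D$ is bounded and only hexagons meeting $Q$ matter, $|\nu_j|\le CU^{\nu_j}(z)$. This proves (8).

Next we claim that
$$\mathbb E\big[(\nabla_yW)^2;\ \chi_y=0\big]\le C\alpha/n\qquad\text{whenever }H_y\cap K\ne\emptyset.\tag{9}$$
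The diagonal terms of the square contribute at most $C\alpha/n$, by (8). For $i<j$, the cross term $\mathbb E[|\nabla_yW_j\,\nabla_yW_i|;\chi_y=0]$ is at most
$$\alpha^{-2}\sum_{x,x'}\nu_j(H_x)\nu_i(H_{x'})\,\mathbb P\big(\chi_y(\omega)=0,\ \chi_y(\omega^x)=\chi_y(\omega^{x'})=1\big).$$
Write $s=R_j$. Three cases cover all pairs $(x,x')$.

- **$|x'-y|<s$.** Sum over $x$ using (6). The contribution is at most $C\alpha\|\nu_i\|_\infty s^{3/4}\le C\alpha/n$.

- **$|x-y|>s^2$.** Sum over $x'$ using (6). The contribution is at most $C\alpha|\nu_j|s^{-5/2}\le C\alpha/n$.

- **$|x-y|\le s^2$ and $|x'-y|\ge s$.** Here the annulus of radii $(2s^2,s/4)$ around $y$ must have six alternating arms. Suppose not, and let $u$ be the bit of Lemma 2. Since $\chi_y(\omega^{x'})=1$ and $x'$ is outside the annulus, flipping $y$ changes $u(\omega)$. Since $\chi_y(\omega^x)=1$ and $x$ is in the inner disc, $f$ does depend on $u$ when the outside sites are those of $\omega$. Hence $\chi_y(\omega)=1$, a contradiction.

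  In the proof of Lemma 1(b) we may therefore use six arms on this annulus, which gains a factor $Cs^{3/4}$. The probability is at most $C\alpha^3k(x,y)k(x',y)s^{3/4}$. By (3) and (5), the contribution is at most $C\alpha/n$.

This proves (9).

*Step 4: conclusion.* Let $g=\min(1,W/b)$. Then $\|g\|^2\le\mathbb EW/b\le C/(nb)$. By (7), the last term in the proposition is at most $C\epsilon$. By (8), (4) and convexity,
$$\mathcal E^{\sigma|_{K^c}}(g)\le C/(nb^2).$$

Now suppose that $H_y$ meets $K$. The gradient $\nabla_yg$ vanishes unless $W<b$ for at least one colour of $y$. So (7) and (9) give
$$\mathbb E(\nabla_yg)^2\le6\epsilon\,\mathbb P(\chi_y=1)+C\alpha/(nb^2).$$
Thus $\mathcal E^{\sigma|_K}(g)\le C\epsilon+C/(nb^2)$. Taking $n$ large finishes the proof. ∎

When $\tau\le\sigma$, we realise each clock as the superposition of a $\tau$-clock and an independent $(\sigma-\tau)$-clock.

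**Corollary 6.** *Let $\tau\le\sigma$ be carried by a polar set, let $Q$ be admissible for $\sigma$, and let $T<\infty$. In the process $\omega_\eta^\sigma$, the probability that a $\tau$-clock rings at a site pivotal for $Q$ before time $T$ tends to $0$ with $\eta$.*

*Proof.* Let $K$ be a compact subset of the polar set, contained in the interior of $Q$, and let $g$ be given by Proposition 5. By (F5), $g$ takes the value $1$ before time $T$ with probability at most $C\sqrt{(1+T)\epsilon}$. By stationarity, the expected number of $\tau|_K$-rings at pivotal sites while $g<1$ is at most $CT\epsilon$. Since $\epsilon$ is arbitrary, the claim holds for $\tau|_K$.

By Lemma 1(a), the expected number of the remaining $\tau$-rings at pivotal sites has upper limit at most $C_QT\int_{Q\setminus K}\kappa\,d\tau$. By admissibility and inner regularity, this is arbitrarily small for a suitable $K$. ∎

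## 5. Proof of Theorem A

Given finitely many quads of $\mathcal Q_\sigma$ and $\epsilon>0$, we can write
$$\sigma=\sigma_1+\sigma_2+\sigma_{\rm sing},\qquad\iint\frac{\sigma_1(dz)\,\sigma_1(dw)}{|z-w|^{5/4}}<\infty,\qquad\int\kappa\,d\sigma_2\le\epsilon,\tag{10}$$
with $\sigma_1$ compactly supported in $D\setminus\Gamma$. To do so, let $\sigma_1$ be the restriction of $\sigma$ to a large compact subset of $(D\setminus\Gamma)\cap\{U^\sigma\le M\}$, with $M$ large.

### 5.1 Finite-dimensional laws

Let $\mathcal C$ be the algebra of functions of finitely many crossing events. For $u_\eta\in L^2(\mathbb P_\eta)$ and $u\in L^2(\mathbb P_0)$, write $u_\eta\to u$ if for every $\epsilon>0$ there is $\phi\in\mathcal C$ with
$$\|u-\phi\|_{L^2(\mathbb P_0)}<\epsilon,\qquad\limsup_\eta\|u_\eta-\phi\|<\epsilon .$$
By (F3), this convergence respects linear combinations, inner products, and products of uniformly bounded families. A family that is asymptotically within $\epsilon$ of a convergent family, for every $\epsilon$, is itself convergent.

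Call $\sigma$ *good* if $P_t^\sigma f$ converges for all $t\ge0$ and $f\in\mathcal C$. Since $P_t^\sigma$ is a contraction, it suffices to check this on a subset of $\mathcal C$ whose span is dense in $L^2(\mathbb P_0)$. The limits then define self-adjoint contractions $\mathsf P_t$, and $u_\eta\to u$ implies $P^\sigma_tu_\eta\to\mathsf P_tu$. By induction, for $t_0\le\dots\le t_m$ and $f_i\in\mathcal C$,
$$\mathbb E\prod_{i=0}^mf_i(\omega_\eta^\sigma(t_i))\longrightarrow\int f_0\,\mathsf P_{t_1-t_0}\big(f_1\,\mathsf P_{t_2-t_1}(f_2\cdots)\big)\,d\mathbb P_0.\tag{11}$$
We show in three steps that every finite measure is good.

*Lebesgue measure.* Let $\mathsf P_t$ be the semigroup of the reversible limit in (F4). For $f,\phi\in\mathcal C$,
$$\|P_tf-\phi\|^2=\langle f,P_{2t}f\rangle-2\langle\phi,P_tf\rangle+\|\phi\|^2\longrightarrow\|\mathsf P_tf-\phi\|^2_{L^2(\mathbb P_0)} .$$
So Lebesgue measure is good.

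*Step measures.* Suppose that $\sigma$ has constant density $c_i$ on each component $D_i$ of $D$ minus a finite union of segments. If $f_i\in\mathcal C$ involves only quads in $D_i$, then for small $\eta$
$$P_t^\sigma\prod_if_i=\prod_iP^{\rm Leb}_{c_it}f_i .$$
The right side converges. By factorization, such products span a dense subspace. So $\sigma$ is good.

*General measures.* Let $f$ be a $\{0,1\}$-valued function of finitely many quads of $\mathcal Q_\sigma$. Such functions span a dense subspace. Corollary 6, applied to the dynamics driven by $\sigma_{\rm sing}$, gives $\|P_t^{\sigma_{\rm sing}}f-f\|\to0$. So (2), (10) and Lemma 1(a) give
$$\|P_t^\sigma f-P_t^{\sigma_{\rm reg}}f\|\to0,\qquad\|P_t^{\sigma_{\rm reg}}f-P_t^{\sigma_1}f\|^2\le Ct\epsilon.\tag{12}$$

Let $\sigma_1^\delta$ be the step measure obtained by spreading $\sigma_1$ uniformly in each square of $\delta\mathbb Z^2$. Given $z$ and $w$, let $z^*$ and $w^*$ be independent uniform points of their squares. For any measure $\tau$,
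$$\mathcal L^\tau f=(f-\tfrac12)\sum_x\tau[x]\,\mathbf 1\{x\text{ is pivotal for }f\}.$$
Consequently $4\|(\mathcal L^{\sigma_1}-\mathcal L^{\sigma_1^\delta})f\|^2$ equals
$$\iint\mathbb E\big[G_\eta(z,w)-G_\eta(z^*,w)-G_\eta(z,w^*)+G_\eta(z^*,w^*)\big]\,\sigma_1(dz)\,\sigma_1(dw).$$

The expectations of $|z^*-w|^{-5/4}$ and $|z^*-w^*|^{-5/4}$ are at most $C(|z-w|\vee\delta)^{-5/4}$. By Lemma 1(b), the integrand is therefore bounded in absolute value by $C|z-w|^{-5/4}$, uniformly in small $\delta$ and $\eta$. This bound is integrable by (10). Lemma 4, the reverse Fatou lemma and (2) now give
$$\lim_{\delta\to0}\limsup_{\eta\to0}\|P_t^{\sigma_1}f-P_t^{\sigma_1^\delta}f\|=0 .$$
Together with (12), this shows that $\sigma$ and $\sigma_{\rm reg}$ are good and have the same limit operators.

### 5.2 Tightness

For every $\epsilon'>0$ there is a finite subfamily of $\mathcal Q_\sigma$ such that configurations agreeing on it are within distance $\epsilon'$ in $\mathscr H$.

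Indeed, otherwise compactness gives configurations $\omega_n,\omega_n'$ that agree on the first $n$ quads and have distinct limits $\omega,\omega'$. Say $Q\in\omega\setminus\omega'$. Since $\omega'$ is closed, there is $Q'\in\mathcal Q_\sigma$ with $Q'<Q$, in the strict order of [SS], and $Q'\notin\omega'$. By the definition of the topology, $Q'\in\omega_n\setminus\omega_n'$ for large $n$. This is a contradiction.

Fix such a finite family and a time $T$. Call a ring *relevant* if it occurs at a site that is pivotal for one of these quads. Between relevant rings, the process oscillates by at most $\epsilon'$. Since $\mathscr H$ is compact, the criterion [EK, Corollary 3.7.4] reduces tightness to the following statement:
$$\lim_{\delta\to0}\limsup_{\eta\to0}\mathbb P\big(\text{there is a relevant ring in }[0,\delta],\text{ or two in }[0,T]\text{ at most }\delta\text{ apart}\big)=0.\tag{13}$$

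Use the decomposition (10). By Corollary 6, with probability tending to one there is no relevant $\sigma_{\rm sing}$-ring. By Lemma 1(a), the probability of a relevant $\sigma_2$-ring is at most $CT\epsilon$.

Relevant $\sigma_1$-rings occur at rate $V=\sum_x\sigma_1[x]\chi_x$. By Lemma 1(b) and (10), $\|V\|$ is bounded as $\eta\to0$. The expected number of these rings in $[0,\delta]$ is at most $\delta\|V\|$. Since $\chi_x$ does not depend on $\omega_x$, the expected number of close pairs is at most
$$T\int_0^\delta\sum_x\sigma_1[x]\,\langle\chi_x,\mathbb E_xP_u^\sigma V\rangle\,du=T\int_0^\delta\langle V,P_u^\sigma V\rangle\,du\le T\delta\|V\|^2 .$$
Letting $\delta\to0$ and then $\epsilon\to0$ proves (13).

Every subsequential limit is stationary, so it has no fixed times of discontinuity. Its finite-dimensional laws are therefore given by (11). This formula identifies it as the reversible Markov process with semigroup $\mathsf P_t$. Parts 1 and 2 of Theorem A follow.

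### 5.3 The freezing criterion

If $\sigma_{\rm reg}=0$, the limit is constant by part 2.

Otherwise there is a square quad, with crossing indicator $f$, and a nonzero measure $\sigma_1\le\sigma$ of finite energy with compact support in its interior. By (F2), $\mathcal E^{\sigma_1}(f)\ge c$. By Lemma 1(b), $\|\mathcal L^{\sigma_1}f\|\le C$. Hence, by (1),
$$\langle f,f-P_t^\sigma f\rangle\ge\langle f,f-P_t^{\sigma_1}f\rangle\ge t\,\mathcal E^{\sigma_1}(f)-\tfrac12t^2\|\mathcal L^{\sigma_1}f\|^2\ge ct-Ct^2 .$$
For a small fixed $t$ this is positive uniformly in $\eta$, so the limit is not constant. ∎

## 6. Proof of Theorem B

For $|\theta|<2$, normalise the chaos $\mu_\theta$ of $h$ to have mean Lebesgue measure. The normalisation of [GHSS] differs by a deterministic density that is locally bounded away from $0$ and $\infty$. This does not change the set of points of $D$ with infinite potential. By the monotonicity of (1) in $\sigma$, it does not change the exponent in Theorem C either.

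We use the following standard facts [RV].

- The measure $\mu_\theta$ a.s. has full support. For $0<p<1$,
$$\mathbb E\,\mu_\theta(B(z,r))^p\le Cr^{(2+\theta^2/2)p-\theta^2p^2/2}.$$
- *Kahane's inequality:* for $\phi\ge0$, the quantity $\mathbb E\exp(-\int\phi\,d\mu_\theta)$ increases when the covariance increases pointwise.
- *Girsanov's formula:* for $F\ge0$,
$$\mathbb E\int F(z,\mu_\theta)\,\mu_\beta(dz)=\int\mathbb E\,F\big(z,e^{\theta\beta\mathsf K(z,\cdot)}\mu_\theta\big)\,dz.$$

Let $h^0$ be the field on the unit disc with covariance exactly $-\log|z-w|$. The next lemma is a form of the Seiberg bound (compare [DKRV]).

**Lemma 7.** *Fix $\theta,\beta\in(-2,2)$ and $s\in\mathbb R$. Almost surely, for $\mu_\beta$-a.e. $z$,*
$$\int|w-z|^{-s}\mu_\theta(dw)<\infty\iff s<2+\theta^2/2-\theta\beta .$$

*Proof.* The case $\theta=0$ is clear. By Girsanov's formula, it suffices to treat $\beta=0$ and a fixed point $z$.

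If $s<2+\theta^2/2$, sum the moment bound over dyadic annuli with $p$ small. The integral then has a finite $p$-th moment.

Now let $s\ge2+\theta^2/2$. First take $h=h^0$ and $z=0$, and let $I(r)$ be the integral over $B(0,r)$. By exact scaling, $I(r)$ has the law of
$$r^{2+\theta^2/2-s}\,e^{\theta N_r}\,I(1),$$
where $N_r$ is an independent centred Gaussian of variance $\log(1/r)$. Since $I(1)>0$, it follows that
$$\liminf_{r\to0}\mathbb P(1\le I(r)<\infty)\ge\tfrac12\,\mathbb P(I(1)<\infty).$$
The left side is $0$, because $I(r)\to0$ whenever it is finite. So $I(1)=\infty$ almost surely.

For general $h$, apply Kahane's inequality near $z$. Compare $h$ with a translate of $h^0$ plus an independent Gaussian constant of variance $\sup|g_0|$. The Laplace transform of the integral is then $0$. ∎

Take $\theta=\beta=\gamma$ and $s=5/4$. If $\gamma^2<3/2$, then a.s. $(\mu_\gamma)_{\rm reg}=\mu_\gamma\ne0$. If $\gamma^2\ge3/2$, then a.s. $(\mu_\gamma)_{\rm reg}=0$. Theorem A now gives Theorem B for almost every $h$. Bounded convergence gives the averaged statement. ∎

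## 7. Proof of Theorem C

Write $\mu=\mu_\gamma$, and let $Q$ be the rectangle. By Theorem B and (1), $\Phi(t)$ is the limit as $\eta\to0$ of
$$\Phi_\eta(t)=\sum_{S\ne\emptyset}\hat f(S)^2e^{-t\mu[S]},$$
which is convex and decreasing in $t$.

### 7.1 Upper bound

We differentiate in $t$, as in the approach of Tassion and Vanneuville [TV] to homogeneous noise. This gives
$$-\Phi_\eta'(t)=\sum_x\mu[x]\sum_{S\ni x}\hat f(S)^2e^{-t\mu[S]}\le\sum_x\mu[x]\,\langle\chi_x,P_t^\mu\chi_x\rangle.\tag{14}$$
The last inner product is the probability, given $h$, that $x$ is pivotal at both times $0$ and $t$.

*One annulus.* Fix a large $L$. Let $F$ be the indicator of four alternating arms across $\{2/L<|w|<1/2\}$, and let $\mu^0$ be the $\gamma$-chaos of $h^0$. Put
$$\psi_\eta(u)=\mathbb E\langle F,P_u^{\mu^0}F\rangle ,$$
which is decreasing in $u$.

The four-arm event is measurable in the scaling limit, and its indicator converges in probability in any coupling in which the configurations converge [GPS13, Lemma 2.9]. For $\gamma<\sqrt{3/2}$, the covariance of any two Borel events at times $0$ and $u$ in the limiting LDP tends to $0$ as $u\to\infty$ [GHSS, Theorem 1.4(i)].

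Combining these facts with (F1), we find a constant $C_0\ge1$, independent of $L$, and a time $u_L$, such that for small $\eta$
$$\psi_\eta(u)\le C_0L^{-5/4}\quad(u\ge0),\qquad\psi_\eta(u)\le C_0L^{-5/2}\quad(u\ge u_L).\tag{15}$$

*Many annuli.* Put $p=q+1$. The equation for $q$ is equivalent to
$$p\,(3/4-\gamma^2/2)+p^2\gamma^2/2=5/4.\tag{16}$$
Fix $t\ge2$ and let $N=\lceil\frac45p\log_Lt\rceil$. For a site $x\in Q$, let $d\le d'$ be its distances to $\partial Q$ and to the nearest corner, both truncated above at $1$. Assume for now that $d\ge\delta$, where $\delta>0$ is fixed as $\eta\to0$.

Put $r_k=dL^{-k}$. Let $F_x$ be the indicator that four alternating arms cross each of the annuli
$$\{2r_{k+1}<|w-x|<r_k/2\},\qquad 0\le k<N.$$
If $x$ is pivotal at both times, then $F_x=1$ at both times. At time $0$ there are also four arms from $x$ to distance $r_N$, three half-plane arms between the scales $d$ and $d'$, and two half-plane arms between the scales $d'$ and $1$. These regions are disjoint, so
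$$\langle\chi_x,P_t^\mu\chi_x\rangle\le C\alpha\,r_N^{-5/4}\,(d/d')^{1.9}(d')^{0.9}\,\langle F_x,P_t^\mu F_x\rangle.\tag{17}$$

By Girsanov's formula,
$$\mathbb E\big[\mu(H_x)\langle F_x,P_t^\mu F_x\rangle\big]=\int_{H_x}\mathbb E\langle F_x,P_t^{\mu^z}F_x\rangle\,dz,\qquad\mu^z=e^{\gamma^2\mathsf K(z,\cdot)}\mu .$$
On the enlarged annulus $A_k=\{r_{k+1}<|w-x|<2r_k/3\}$ we have $\mu^z\ge c\,r_k^{-\gamma^2}\mu$.

Put $s_k=\log(3L/r_k)+\sup|g_0|$. Let $\mathsf B$ be a Brownian motion, and let the $h^0_k$ be independent copies of $h^0$, independent of $\mathsf B$. Define
$$h'(w)=\mathsf B_{s_k}+h^0_k\big((w-x)/r_k\big),\qquad w\in A_k .$$
The covariance of $h'$ dominates $\mathsf K$ on $\bigcup_kA_k$. Within one annulus this is immediate. For $k<l$ it follows from $\operatorname{dist}(A_k,A_l)\ge r_k/(3L)$.

By (1), $\langle F_x,P_t^\sigma F_x\rangle$ is a positive combination of functions of the form $\exp(-\int\phi\,d\sigma)$ with $\phi\ge0$. So Kahane's inequality lets us replace $h$ by $h'$ in an upper bound. Given $\mathsf B$, the annuli are then independent.

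Rescale $A_k$ by $1/r_k$, and use $\alpha_\eta\asymp r_k^{5/4}\alpha_{\eta/r_k}$. The rates become those of an independent copy of the $\mu^0$-dynamics at mesh $\eta/r_k$, multiplied by at least
$$c\,r_k^{3/4-\gamma^2}e^{\gamma\mathsf B_{s_k}-\gamma^2s_k/2}\ge c_Le^{-Y_k},\qquad Y_k:=(3/4-\gamma^2/2)s_k-\gamma\mathsf B_{s_k}.$$
Let $N_*$ be the first $k\ge0$ with $c_Lte^{-Y_k}<u_L$. By (15),
$$\mathbb E\langle F_x,P_t^{\mu^z}F_x\rangle\le\mathbb E\prod_{k<N}\psi_{\eta/r_k}\big(c_Lte^{-Y_k}\big)\le\big(C_0L^{-5/4}\big)^N\,\mathbb E\,L^{-\frac54\min(N_*,N)}.\tag{18}$$

By (16), $\exp(pY_k-\frac54s_k)$ is a martingale of mean one. Optional stopping gives
$$\mathbb E\,L^{-\frac54N_*}\le C_L\,t^{-p}d^{-5/4}.$$
Also $L^{-\frac54N}\le t^{-p}$. Combining these bounds with (17) and (18), we obtain
$$\mathbb E\big[\mu[x]\,\langle\chi_x,P_t^\mu\chi_x\rangle\big]\le C_L\,\eta^2\,d^{-0.6}(d')^{-1}\,C_0^N\,t^{-p}.$$

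*Summation.* The function $d^{-0.6}(d')^{-1}$ is integrable on $Q$. By Lemma 1(a), the sites within distance $\delta$ of $\partial Q$ contribute at most
$$C\int_{\operatorname{dist}(z,\partial Q)\le2\delta}\kappa(z)\,dz$$
to the expectation of (14). This tends to $0$ with $\delta$.

Given $\epsilon\in(0,q)$, choose $L$ so large that $C_0^N\le C_0t^\epsilon$. Then
$$\limsup_{\eta\to0}\mathbb E[-\Phi_\eta'(t)]\le C_\epsilon\,t^{-q-1+\epsilon}.$$
By convexity, $\mathbb E\Phi(t)-\mathbb E\Phi(2t)\le C_\epsilon t^{-q+\epsilon}$. Since $\mathbb E\Phi(t)\to0$ by the mixing result quoted above, summing over the times $2^jt$ gives
$$\mathbb E\,\Phi(t)\le C_\epsilon\,t^{-q+\epsilon}.$$
Markov's inequality, the Borel–Cantelli lemma along $t=2^j$, and monotonicity then give $\Phi(t)\le t^{-q+o(1)}$ almost surely.

### 7.2 Lower bound

Fix a closed disc $B_0$ in the interior of $Q$. Let $B=B(z,r)$, with $z\in B_0$, $r$ small and $\eta\ll r$. By [GPS10, Section 3] and (F1),
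$$\sum_{\emptyset\ne S\subset B}\hat f(S)^2\ge c\,r^{5/2}.$$

For $x\in B$, the variable $\mathbb E[\chi_x\mid\omega|_B]$ has mean at most $C\alpha$. It is also at most $Cr^{5/4}$, because four arms must leave $B$. Therefore
$$\sum_{S\subset B}\hat f(S)^2\mu[S]=\frac14\sum_{x\in B}\mu[x]\,\big\|\mathbb E[\chi_x\mid\omega|_B]\big\|^2\le Cr^{5/4}\mu(B(z,2r)).$$
Jensen's inequality now yields
$$\sum_{\emptyset\ne S\subset B}\hat f(S)^2e^{-t\mu[S]}\ge c\,r^{5/2}\exp\big(-Ct\,r^{-5/4}\mu(B(z,2r))\big).\tag{19}$$

It remains to find many discs of small $\mu$-mass. Put $\beta=-q\gamma$. The equation for $q$ gives $|\beta|\le1$. For small $\epsilon>0$, set
$$a_1=2+\gamma^2/2+q\gamma^2-\epsilon,\qquad a_2=2-q^2\gamma^2/2-\epsilon .$$
Apply Lemma 7 with $(\theta,s)=(\gamma,a_1)$ and with $(\theta,s)=(\beta,a_2)$. Almost surely, there are $M<\infty$ and a set $E\subset B_0$ with $\mu_\beta(E)>0$ such that
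$$\mu(B(z,r))\le Mr^{a_1},\qquad\mu_\beta(B(z,r))\le Mr^{a_2}\qquad(z\in E,\ r>0).$$

By the second bound, a maximal $3r$-separated subset of $E$ has at least $c(h)\,r^{-a_2}$ points. The discs of radius $r$ around these points are disjoint. Choose $r$ so that $t\,r^{a_1-5/4}=1$, sum (19) over these discs, and let $\eta\to0$. For large $t$ this gives
$$\Phi(t)\ge c(h)\,r^{5/2-a_2}=c(h)\,t^{-(5/2-a_2)/(a_1-5/4)} .$$
As $\epsilon\to0$, the ratio in the exponent tends to
$$\frac{1/2+q^2\gamma^2/2}{3/4+\gamma^2/2+q\gamma^2}=q .$$
Hence $\Phi(t)\ge t^{-q-o(1)}$ almost surely. By Fatou's lemma, the same lower bound holds for $\mathbb E\,\Phi(t)$. ∎
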